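# The magic manifold is the smallest orientable hyperbolic 3-manifold with three cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complement of the alternating 3-chain link is the unique orientable hyperbolic 3-manifold of least volume with three cusps. It follows that the virtual trefoil is the non-classical virtual link of least volume, as conjectured by Adams et al. The proof is not computer-assisted beyond the published results it cites.

## 1. Introduction

All 3-manifolds are orientable, and hyperbolic manifolds are complete and of finite volume. Let $v_3=1.0149\ldots$ and $v_8=3.6638\ldots$ be the volumes of the regular ideal tetrahedron and octahedron.

The least volume of a hyperbolic 3-manifold with $n$ cusps is $2v_3$ for $n=1$ (Cao–Meyerhoff [CM]), $v_8$ for $n=2$ (Agol [Ag]), and $2v_8$ for $n=4$ (Yoshida [Y1]). For $n=3$ the conjectured minimizer [MP, Ag] is the *magic manifold* $\mathbb M$, the complement of the alternating 3-chain link. It has

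$$\operatorname{vol}(\mathbb M)=5.3334\ldots<\tfrac32v_8=5.4957\ldots$$

To my knowledge, the best published lower bound for three cusps is $v_8$, which follows from [Ag] by Dehn filling. Zhang [Zh] obtained the bound $\frac32v_8$ when every second homology class is "libroid", a hypothesis that $\mathbb M$ does not satisfy. He reduced the general case to a conjecture on volumes of sutured manifolds. We settle the three-cusp problem unconditionally, without using that conjecture.

**Theorem A.** *If $M$ is a hyperbolic 3-manifold with at least three cusps, then $\operatorname{vol}(M)\ge\operatorname{vol}(\mathbb M)$, with equality only if $M\cong\mathbb M$.*

The main new volume estimate is the following.

**Theorem B.** *A connected hyperbolic 3-manifold with a torus cusp and disconnected totally geodesic boundary has volume at least $\frac32v_8$.*

Theorem A also proves Conjecture 1 of [A+].

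**Corollary C.** *Every non-classical tg-hyperbolic virtual link has volume at least $5.3334\ldots$. Equality holds only for the virtual trefoil, up to mirror images.*

**Strategy.** Take a three-cusped manifold $M$ of least volume. For suitable vertices of its Thurston norm ball, we find a surface whose guts are bounded by two thrice-punctured spheres and can be glued up into another three-cusped manifold. By minimality, cutting along this surface loses no volume, so the surface is totally geodesic. Three such surfaces show that $M$ is a Dehn filling of a cover of the Whitehead link complement, and we finish by computation. Theorem B excludes the main competing shape of guts.

The use of guts and annular compressions comes from Agol [Ag]. Their relation to the Thurston norm, and the idea of pushing a surface across a non-product region, appear in [AZ, Zh].

## 2. Taut surfaces and guts

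In §§2–3, $M$ is any cusped hyperbolic 3-manifold, compactified by tori. We identify $H^1(M)$ with $H_2(M,\partial M)$. The Thurston norm $x$ is a norm whose unit ball is a rational polytope [T2]. A *pants* is a three-holed or thrice-punctured sphere.

### Taut surfaces

A nonempty properly embedded oriented surface $S$ is *taut* if every component has $\chi<0$ and $-\chi(S)=x([S])$. Its boundary curves on a torus $T$ may have both orientations. We say that $S$ meets $T$ *coherently* if there is at least one such curve and all have the same orientation.

We use the following standard facts.

- A taut surface is essential: it is $\pi_1$-injective, and no essential arc in it is homotopic rel endpoints into $\partial M$. Any nonempty union of its components is taut.
- An oriented surface in a class $z\ne0$, with no sphere or disc components, has $-\chi\ge x(z)$. If equality holds, deleting its annuli and tori leaves a taut representative of $z$.
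- Tubing together two adjacent, oppositely oriented boundary curves preserves tautness. So a class vanishing on $T$ has a taut representative missing $T$.

A taut surface is *maximal* if it has as many boundary curves as possible among taut surfaces in its class. Suppose an embedded annulus, with interior disjoint from $S$, joins an essential non-peripheral curve of $S$ to $\partial M$. Surgery along it gives a taut surface with two more boundary curves. Thus a maximal surface admits no such annulus. By the annulus theorem, it has no accidental parabolics.

### Guts

Cut $M$ along an oriented essential surface $S$ to obtain $Z$. Its boundary consists of a *bottom* $S_-$, a *top* $S_+$, and a *parabolic locus* of annuli and tori from $\partial M$.

The characteristic annuli [JS, Jo], which double along $S_\pm$ to the JSJ tori of the double of $Z$, cut $Z$ into pieces of three kinds (see [Y1, §2]):

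- $I$-bundles over surfaces with $\chi<0$, whose union is the *window*;
- solid tori and copies of $T^2\times I$, no two of which are adjacent;
- acylindrical pieces, whose union $G$ is the *guts*.

The guts are hyperbolic with geodesic boundary $G\cap S_\pm$. The rest of $\partial G$ consists of annular and torus cusps. Every component of $G$ has $\chi<0$.

Any acylindrical piece cut off by incompressible annuli is a component of the guts. Any essential annulus with boundary in $S_\pm$ can be isotoped off the characteristic annuli. Any essential $I$-bundle with $\chi<0$ can be isotoped into the window.

The *non-product part* $N$ is the closure of the complement of the window in $Z$.

**Theorem 2.1.**

1. (Miyamoto [Mi].) *A hyperbolic manifold with geodesic boundary $R$ has volume at least $\frac12v_8|\chi(R)|$.*
2. (Agol–Storm–Thurston [AST, Theorem 9.1].) $\operatorname{vol}(M)\ge\operatorname{vol}(G)\ge v_8|\chi(G)|$.
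3. (Calegari–Freedman–Walker [CFW, Theorem 5.5].) *If $S$ is connected and maximal and $\operatorname{vol}(M)=\operatorname{vol}(G)$, then $S$ is isotopic to a totally geodesic surface.*

Part 3 is used in this form in [Ag, Y1]. Since [CFW] treats the case where $Z$ is acylindrical, we include a reduction to that case.

As $G\neq\emptyset$ and $S$ has no accidental parabolics, $\Gamma=\pi_1S$ is quasi-Fuchsian. Its convex hull is cocompact outside the cusp horoballs, and every loxodromic axis leaves those horoballs. So $\Gamma\cap g\Gamma g^{-1}$ contains a loxodromic for only finitely many nontrivial double cosets $\Gamma g\Gamma$. By separability [Wi], some subgroup of finite index $d$ contains $\Gamma$ and misses these double cosets. Cutting the corresponding cover along the lift of $S$ gives an acylindrical manifold $G'$. Apply part 2 to the cover, and then to the double of $G'$ cut along all copies of the preimage of $S$. This gives $d\operatorname{vol}(M)\ge\operatorname{vol}(G')\ge d\operatorname{vol}(G)$. Equality holds throughout, so the acylindrical case applies.

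**Lemma 2.2.** *If $S$ is taut, each window component is a product running from $S_-$ to $S_+$. Hence $\chi(G\cap S_+)=\chi(G\cap S_-)=\chi(G)$.*

*Proof.* Otherwise the horizontal boundary of some component lies entirely in $S_+$ or entirely in $S_-$. Replace that part of $S$ by the vertical boundary. The result is homologous to $S$, has no spheres or discs, and has larger Euler characteristic. This is impossible. ∎

**Lemma 2.3** (cf. [Ag]). *If $S$ is maximal, every component of the parabolic locus is a vertical annulus of the window or a cusp of the guts.*

*Proof.* Suppose a component lies in a solid torus or $T^2\times I$ piece. Let $A$ be a characteristic annulus on that piece. If both curves of $\partial A$ were peripheral in $S$, then $A$ would extend to an incompressible proper annulus of $M$ disjoint from $S$. That annulus is boundary-parallel, so $A$ would be parallel into $S_\pm$ or to a parabolic annulus, which it is not. Thus a curve of $\partial A$ is non-peripheral. It is joined to $\partial M$ by an annulus inside the piece, contradicting maximality. ∎

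### Blocks

A *block* is a connected hyperbolic manifold whose geodesic boundary has two components $R_+$ and $R_-$, each with $\chi=-1$. By Lemma 2.2, guts of a taut surface with $\chi=-1$ form a block.

The surfaces $R_\pm$ and the annular cusps form a closed surface of genus two. So there are two types of block.

- *Theta type.* Both $R_\pm$ are pants, and three annular cusps join $R_+$ to $R_-$.
- *Dumbbell type.* One annular cusp $\gamma$ joins $R_+$ to $R_-$. It separates the genus two surface into one-holed tori $R_\pm^*$. Either $R_\pm=R_\pm^*$, or $R_\pm$ is a pants and $R_\pm^*$ contains a further annular cusp $\alpha_\pm$.

## 3. Vertices of the norm ball

A *vertex class* is a primitive integral class on the ray through a vertex of the norm ball. Its taut representatives are connected, because the class of every component must lie on that ray.

**Lemma 3.1.** *Every vertex class has a maximal representative whose non-product part is connected or empty.*

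*Proof.* For $g\in\pi_1M$, let $\ell_S(g)$ be the translation length of $g$ on the tree dual to the lifts of $S$ to the universal cover. There are only finitely many maximal representatives up to isotopy ([JO], or [T1, Corollary 8.8.6]). Enumerate $\pi_1M$, and choose a maximal $S$ for which $\ell_S$ is lexicographically largest.

Suppose $N=N_1\sqcup N_2$ with both parts nonempty. Form $S_i$ from $S_-$ by replacing $S_-\cap N_i$ with $S_+\cap N_i$ and the frontier annuli of $N_i$. Push $S_i$ off $S_\pm$. It is homologous to $S$, and each of its components contains the base of a window component. Moreover,

$$\chi(S_1)+\chi(S_2)=2\chi(S),\qquad |\partial S_1|+|\partial S_2|=2|\partial S|.$$

So $S_1$ and $S_2$ are both taut and maximal.

The surface $S_i$ divides $Z$ into a lower part $L_i\simeq S_-\cup N_i$ and an upper part $U_i\simeq S_+\cup N_{3-i}$. Collapsing the window downwards or upwards gives

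$$\pi_1Z=\pi_1L_1*_{\pi_1S_-}\pi_1L_2=\pi_1U_1*_{\pi_1S_+}\pi_1U_2.$$

We claim that $\ell_{S_1}+\ell_{S_2}\ge2\ell_S$. It suffices to show that any two distinct lifts $\Pi,\Pi'$ of $S$ bounding one lift of $Z$ are separated by at least two lifts of $S_1$ and $S_2$ in total.

If one is a top and the other a bottom, each $S_i$ contributes. If both are bottoms, each contribution is even. Were both contributions zero, we would have $\Pi'=h\Pi$ with $h\in\pi_1L_1\cap\pi_1L_2=\pi_1S_-$, and so $\Pi'=\Pi$. Two tops are handled in the same way. This proves the claim.

The choice of $S$ now forces $\ell_{S_1}=\ell_{S_2}=\ell_S$. So every element of $\pi_1Z$ is elliptic in the splitting $\pi_1L_1*_{\pi_1S_1}\pi_1U_1$, and this splitting is trivial. By Stallings' theorem [He, Theorem 10.2], $L_1$ or $U_1$ is homeomorphic to $S_1\times I$. Since $S$ and $S_1$ are homeomorphic, it is a product between them. Then $N_1$ or $N_2$ is a product too, and belongs to the window. This is a contradiction. ∎

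**Lemma 3.2.** *If $S$ is a taut representative of a vertex class $z$, then the image of $H_1(N;\mathbb Q)$ in $H_1(M;\mathbb Q)$ has dimension $b_1(M)-1$.*

*Proof.* We must show that an integral class $u$ vanishing on $N$ is a multiple of $z$.

The restriction of $u$ to $Z$ is dual to a vertical surface $c\times I$ in the window. Here $c$ is a system of essential oriented curves and arcs, with endpoints on $\partial M$. Its two ends $c_\pm\subset S$ are both dual to $u|_S$. Isotope them into minimal position.

There is an integer function $h$ on the regions $Q$ of $S\setminus(c_+\cup c_-)$ such that $c\times I+\sum h(Q)Q$ is a relative cycle. After adding a constant to $h$, it represents $u$. For large $k$, the cycles

$$\pm\, c\times I+\sum_Q(k\pm h(Q))\,Q$$

resolve by oriented cut-and-paste into embedded surfaces $\Sigma^\pm$ representing $kz\pm u$.

Give each piece the index $\chi-\frac14\#\{\text{corners}\}$. Vertical pieces have index zero, and each $Q$ has nonpositive index by minimal position. The Euler characteristic of a component of $\Sigma^\pm$ is the sum of the indices of its pieces. Thus $\Sigma^\pm$ have no spheres or discs, and $\chi(\Sigma^+)+\chi(\Sigma^-)=2k\chi(S)$. Therefore

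$$x(kz+u)+x(kz-u)\le x(2kz).$$

As $z$ is a vertex class, both $kz\pm u$ lie on its ray. ∎

**Lemma 3.3.** *Let $S$ and $\Sigma$ be maximal, with $x([S]+[\Sigma])=x([S])+x([\Sigma])$. Suppose they meet a boundary torus $T$ coherently, with the same slope but opposite orientations. Then some annulus of $T\setminus\partial S$ is a cusp of the guts of $S$.*

*Proof.* Put the boundaries in minimal position and, subject to this, minimize $|S\cap\Sigma|$. All curves and arcs of intersection are then essential in both surfaces.

No intersection curve is parallel, in either surface, to a boundary curve on $T$. Indeed, by maximality an innermost such curve would also be peripheral in the other surface. The two collars would form a boundary-parallel annulus, and an isotopy would remove the curve.

Let $\Sigma_k$ be the oriented sum of $\Sigma$ and $k$ parallel copies of $S$. It has no spheres or discs, and its components meeting $T$ have $\chi<0$. By additivity of the norm, it is taut after deleting annuli and tori.

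Choose an annulus $A$ of $T\setminus\partial S$ containing $m\ge1$ curves of $\partial\Sigma$. By Lemma 2.3, it suffices to show that $A$ is not in the window. Suppose it is. Take a vertical rectangle $\delta\times I$ with both vertical sides in $A$, where $\delta$ is an essential arc. Extend it at each end through the $k$ copies of $S$.

The preimage of $\Sigma_k$ in this rectangle is the jump set of an integer function. Up either vertical side, the function rises $k$ times, falls $m$ times, and rises $k$ times. Fix a half-integer level crossed during the fall on the left side. For large $k$ this level set misses the top and bottom sides. It has three endpoints on the left and at most three on the right.

No arc of the level set joins two left endpoints, since such an arc would join distinct boundary curves of $\Sigma_k$ and be homotopic into $T$. So three arcs cross the rectangle.

Tube the $m$ falling boundary curves to the preceding $m$ rising curves by nested annuli. The lower two crossing arcs close up through the tubes into a loop, which is null-homotopic in $M$. But the tube cores cut this loop into two essential arcs, each homotopic to $\delta$. So the loop is essential in the tubed surface, contradicting tautness. ∎

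## 4. Blocks of small volume

**Proposition 4.1.** *Let $G$ be a block with $\operatorname{vol}(G)<\frac32v_8$.*

1. *If both $R_\pm$ are pants, the cores of the annular cusps span $H_1(G;\mathbb Q)$.*
2. *$G$ has no torus cusp.*

This implies Theorem B: by Theorem 2.1(1), a counterexample to that theorem would be a block.

The annular cusps of a block span a subspace of dimension at most two, whereas a torus cusp forces $b_1(G)\ge3$. So if the proposition fails, then up to exchanging signs there is a nonzero $u\in H^1(G;\mathbb Z)$ in one of two situations.

- **Case I.** Both $R_\pm$ are pants, and $u$ vanishes on all annular cusps.
- **Case II.** $G$ has a torus cusp $T_0$, $R_-$ is a punctured torus, and $u$ vanishes on $R_+^*$, hence on all annular cusps.

Let $W$ be the double of $G$. Let $\tau$ be its reflection and $\varpi:W\to G$ the folding map. We call $R_+\cup R_-$ the *mirror*, and call the doubles of annular cusps *doubled cusps*. Since $\operatorname{vol}(W)<3v_8$,

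$$\text{every essential surface in $W$ has guts with }\chi\ge-2.\tag{$*$}$$

We use one symmetric surface to determine the structure of $W$ near $R_+$. We then construct a second surface violating $(*)$.

### Step 1. A symmetric taut surface

The class $\varpi^*u$ vanishes on the doubled cusps. Choose a taut representative missing them and meeting the mirror in essential closed curves. Its two halves give surfaces in $G$ dual to $u$. Their doubles represent $\varpi^*u$, have no spheres or discs, and have average Euler characteristic $-x(\varpi^*u)$. So both doubles realize the norm.

Take one half, and slide its peripheral boundary curves on $R_\pm$ into the annular cusps. In Case II, its nonseparating curves on $R_+^*$ are parallel and sum to zero, so we also tube them off in pairs. Neither operation changes $\chi$ or the dual class.

Let $F$ be a component of the result with $\chi<0$, and put $S=F\cup\tau F$. Then $S$ is taut, $\tau$ preserves its co-orientation, and $z=[S]$ vanishes on every doubled cusp. In Case I, $S$ misses the mirror. In Case II, it misses $R_+^*$ and meets $R_-$ only in parallel nonseparating curves.

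### Step 2. The guts form a block

Let $Z$ be $W$ cut along $S$, and let $H$ be its guts. The group $(\mathbb Z/2)^2$ acts on the double of $Z$. By equivariant torus decomposition and geometrization [MS, DL], we may take the decomposition of $Z$ to be $\tau$-invariant, with $\tau$ acting isometrically on $H$.

The characteristic annuli cut $R_+$ along essential curves. Exactly one resulting piece $R'$ has $\chi=-1$, and the rest are annuli. If $R'$ lay in a window component, it would be horizontal there [Wa], and $\tau$ would exchange the top and bottom of that component. This is impossible, so $R'\subset H$.

The surface $R'$ is totally geodesic and disjoint from the geodesic boundary of $H$. Cutting along it and applying Theorem 2.1 gives

$$3v_8>\operatorname{vol}(H)\ge v_8\bigl(|\chi(H)|+1\bigr).$$

Hence $H$ is a block. Its two boundary surfaces $P_\pm=H\cap S_\pm$ are connected and $\tau$-invariant, so they meet the mirror. This rules out Case I. From now on we are in Case II, and $S$ is connected and meets $R_-$.

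### Step 3. The shape of the guts

Put $X=H\cap G$. It is a convex hyperbolic manifold whose geodesic faces meet at right angles. The faces are $R'$, the two surfaces $F_\pm=P_\pm\cap G$, and the components of $Q=H\cap R_-$. Every edge lies between $Q$ and one of $F_\pm$.

The cusp cross-sections of $X$ are tori, annuli and rectangles. Each rectangle has two opposite sides on $Q$ and two on $F_+\cup F_-$. Let $r$ be the number of rectangles. A face with $c$ ideal vertices at rectangles has area $\pi c-2\pi\chi$.

Each $F_\pm$ has area $\pi$, so it is a triangle or an annulus with one ideal vertex. Therefore $r\in\{1,2,3\}$ and $\chi(F_+)+\chi(F_-)=r-1$.

The curves $S\cap R_-$ cut $R_-$ into annuli and one pants with $\gamma$ as a boundary curve. The characteristic annuli cut these further, along essential curves and along essential arcs with endpoints on $S$. For a resulting piece with $c$ such arcs in its boundary, $\pi c-2\pi\chi$ is nonnegative, and these numbers sum to $2\pi$.

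Now $\operatorname{area}(Q)=2\pi(r-\chi(Q))$ is a positive multiple of $2\pi$. So $\chi(Q)=r-1$, and $Q$ contains every piece of positive area. In particular, $Q$ has a puncture homotopic to $\gamma$.

If $r=3$, then $Q$ consists of two triangles and has no puncture, so $r\ne3$. Counting faces, edges and rectangles gives

$$\chi(\partial X)=\chi(R')+\chi(Q)+\chi(F_+)+\chi(F_-)-2r+r=r-3.$$

This number is even, so $r=1$.

Each of the two ideal vertices of $Q$ lies between an edge of $F_+$ and an edge of $F_-$. They therefore lie on a common boundary bigon, and $Q$ is a once-punctured bigon. There are no closed edges, so $F_\pm$ are once-punctured monogons. The faces $Q,F_+,F_-$ and the rectangle together form a pants $C\subset\partial X$, whose boundary lies in annular cusps.

Push $C$ into $X$. An embedded pants with essential boundary curves in cusps is isotopic to a totally geodesic one [Ad]. By convexity, that representative lies in $X$. It is either interior to $X$ or equal to $R'$, the only face without edges. In the first case, cutting $H$ along both it and $R'$ gives $\operatorname{vol}(H)\ge3v_8$, a contradiction. So $C$ is parallel to $R'$, and

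$$X\cong C\times I.$$

It follows that $R'$ is the pants obtained by cutting $R_+^*$ along a nonseparating curve $\alpha$. Since $\alpha$ is not homotopic to $\gamma$, the product joins the puncture of $Q$ to the $\gamma$ end of $R'$. It joins the punctures of $F_\pm$ to the two $\alpha$ ends.

After doubling, $H$ has the following description.

- Each $P_\pm$ is a pants, with boundary curves $a_\pm$, $\tau a_\pm$ and $\rho_\pm$. The first two are homotopic to $\alpha$, and $\tau$ reflects the third.
- Annular cusps $A_\pm$ join $a_\pm$ to $\tau a_\pm$. A third annular cusp joins $\rho_-$ to $\rho_+$.
- The only torus cusp is the double $T_\gamma$ of $\gamma$.

In particular, $S$ misses every doubled cusp.

In $C$, take an arc from the $\gamma$ boundary to itself that passes through the rectangle and separates $F_+$ from $F_-$. Its product with $I$ doubles to a pants $\Phi_0\subset H$, with two boundary curves on $T_\gamma$ and one on the third annular cusp. By [Ad], $\Phi_0$ cuts $H$ into acylindrical pieces $H_\pm\supset P_\pm$.

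The annulus $R_+^*\setminus R'$, pushed off $\partial W$ if necessary, joins $A_-$ to $A_+$ outside $H$. Thicken it and add it to $H$, obtaining $J\subset Z$. Then $J$ has top $P_+$ and bottom $P_-$, and its frontier consists of three annuli running from top to bottom.

Let $\Phi$ be the union of $\Phi_0$ and a cross-sectional annulus of the added solid torus. Then $\chi(\Phi)=-1$, and $\Phi$ has one boundary curve on each frontier annulus of $J$. It cuts $J$ into a lower half $J_-\supset H_-$ and an upper half $J_+\supset H_+$.

### Step 4. Following a pants through the window

Regard $P^{-1}=P_+$ and $P^0=P_-$ as subsurfaces of $S$. For $i\geq0$, if $P^i$ can be isotoped into the top of the window, project it down through the window to obtain $P^{i+1}$.

The pants $P^0$ misses the bottom of the window, and the projection is injective. So $P^0,P^1,\ldots$ are pairwise disjoint up to isotopy. The process therefore stops at some $P^m$ which **cannot be isotoped into the top of the window**. Note that $P^0,\ldots,P^{m-1}$ are disjoint from $P_+$.

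Give $S$ a $\tau$-invariant hyperbolic metric and use geodesic representatives. Projection through the window commutes with $\tau$ up to isotopy. So each $P^i$ is $\tau$-invariant, with boundary curves $a^i,\tau a^i,\rho^i$. In $W$ these are homotopic to $\alpha,\alpha,\rho_-$ respectively.

A $\tau$-invariant simple geodesic in $S$ either lies in $R_-$ or is the double of an arc, in which case $\varpi$ kills it. The curve $\alpha$ is not killed by $\varpi$. Nor is it homotopic to a closed geodesic of $R_-$. Hence $a^i\ne\tau a^i$, and we may label these curves so that $a^i$ lies in $F$, off the mirror. The curve $\rho^i$ is killed by $\varpi$, so it is the double of an arc in $F$.

**Claim 1.** *The boundary curves of $P^{-1},\ldots,P^m$ are non-peripheral and pairwise non-isotopic in $S$.*

Each of $\langle\alpha\rangle$ and $\langle\rho_-\rangle$ is normalized by a reflection lifting $\tau$. If it is parabolic, it therefore belongs to a doubled cusp. Since $S$ misses those cusps, the curves are non-peripheral. It also follows that the normalizer of either group in $\pi_1W$ is cyclic or is the group of a doubled cusp. In both cases $z$ vanishes on it.

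Curves of type $a$ and type $\rho$ are distinguished by $\varpi$, and we have seen that $a^i\ne\tau a^i$. Suppose that curves of the same type on $P^i$ and $P^j$ are isotopic, with $i<j$. Combine this isotopy with the annuli through the window and the frontier of $J$, and with $A_-$ if needed. We obtain a homotopy of the curve to itself. Its track is an element $g$ of the normalizer with $z(g)=\pm(j-i)\ne0$. This proves Claim 1.

**Claim 2.** *If $P^m$ and $P_+$ overlap essentially, the subsurface $S'$ that they fill has $\chi(S')\le-3$.*

Take $S'$ to be $\tau$-invariant, and put $F'=S'\cap G$. This connected surface contains the non-isotopic curves $a^m$ and $a^{-1}$, so $\chi(F')\le-1$. Also

$$\chi(S')=2\chi(F')-\#\{\text{arcs of }S'\cap R_-\}.$$

If $\chi(S')\ge-2$, there are no such arcs, and $F'$ is a pants or a one-holed torus with a boundary circle on the mirror.

If $F'$ is a pants, its other boundary curves are $a^m$ and $a^{-1}$. There is only one essential simple arc from the mirror circle to itself. So $\rho^m$ is isotopic to $\rho^{-1}$, contrary to Claim 1.

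If $F'$ is a one-holed torus, then $F'=F$ and $S$ is closed. The torus $T_0$ is not in $H$, so it lies in a $T^2\times I$ piece. That piece is not $\tau$-invariant, so it misses the mirror. It meets $F$ in an essential annulus disjoint from $a^0$ or from $a^{-1}$. The core of this annulus is therefore parallel in $F$ to $a^0$, $a^{-1}$ or $\partial F$. None of these is homotopic into $T_0$. This proves Claim 2.

### Step 5. The contradiction

Arrange that $P^0,\ldots,P^m$ are disjoint, and are joined by disjoint product columns $K_1,\ldots,K_m$ in the window. Here $K_i$ has top $P^{i-1}$ and bottom $P^i$. In $W$, the union $J_-\cup K_1\cup\dots\cup K_m$ is an embedded tower meeting $S$ in $P^0,\ldots,P^m$.

Push $P^0$ up across $J_-$, replacing it by $\Phi$ and three vertical annuli. Then push $P^1$ across a slightly smaller copy of $K_1\cup J_-$, and continue in this way. Let $S_j$ be the surface obtained after $j$ pushes. It is homologous to $S$ and has the same Euler characteristic. By Claim 1 all its components have $\chi<0$, so it is taut.

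Make $S_m$ and $S_{m+1}$ disjoint by a small push. They divide $W$ into two layers.

- The layer above $S_m$ consists of a product and a copy of $J_-$ with bottom $P^m$.
- The layer $L$ below $S_m$ is obtained from $Z$ by deleting $J_-$ and replacing each column $K_i$ by $\Phi\times I$.

The guts of these layers contain $H_-$ and $H_+$ respectively. These pieces meet $S_m$ in $P^m$ and $P_+$.

Now cut $W$ along $S_{m+1}$ alone, and let $\Omega$ be the window. After an isotopy, $S_m$ meets each component of $\Omega$ in horizontal slices [Wa]. There is at least one slice, since $S_m$ separates top from bottom. Two consecutive slices would bound a product with both faces on the same side of $S_m$, which is impossible by the proof of Lemma 2.2. So $Y=S_m\cap\Omega$ is a copy of the base of $\Omega$. By $(*)$,

$$\chi(S_m\setminus Y)\ge-2.$$

The surface $Y$ bounds a product in each layer. It can therefore be isotoped off both $P^m$ and $P_+$, and hence off the subsurface they fill. That subsurface lies in the part common to $S$ and $S_m$. By Claim 2, the two pants are disjoint. Thus $S_m\setminus Y$ consists of these two pants together with annuli.

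Let $b$ be a boundary curve of $P^m$. By Claim 1, the adjacent component of $S\setminus\bigcup_{i=-1}^mP^i$ has $\chi<0$. So $b$ is parallel to a curve of $\partial Y$, and it spans an annulus from the top of $L$ to the bottom.

We may make this annulus disjoint from $J_+$ and the columns $\Phi\times I$. To do so, first remove inessential circles and arcs of intersection with their frontier annuli. If an essential circle remains, leave the annulus just before the first such circle and follow a parallel copy of that frontier annulus to the bottom.

The resulting annulus lies in the part common to $L$ and $Z$. So every curve of $\partial P^m$ spans an essential annulus in $Z$, and can be isotoped off the characteristic annuli of $Z$. Being a pants, $P^m$ is then isotopic into one piece of $S_+$. That piece is not $P_+$, so it lies in the top of the window. This contradicts the choice of $m$, and proves Proposition 4.1. ∎

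## 5. Proof of Theorem A

Volumes are well-ordered, and hyperbolic Dehn filling strictly decreases volume [T1]. So it suffices to take $M$ of least volume among manifolds with exactly three cusps $T_1,T_2,T_3$, and to prove that $M\cong\mathbb M$.

We have $\operatorname{vol}(M)\le\operatorname{vol}(\mathbb M)<\frac32v_8$. Hence the guts of any taut surface are empty or form a block satisfying Proposition 4.1.

### Step 1. No nonzero class vanishes on two cusps

Let $S$ be a maximal surface. It meets every cusp, by Lemma 2.3 and Proposition 4.1(2). If it meets $T_i$ incoherently, then $T_i$ contains one parabolic annulus with both ends on $S_+$ and one with both ends on $S_-$. By Lemmas 2.2 and 2.3, these are the cusps $\alpha_\pm$ of a dumbbell block. This can happen for only one $i$, which proves the assertion.

The restriction $H^1(M;\mathbb Q)\to H^1(\partial M;\mathbb Q)$ is therefore injective. Its image is Lagrangian, so $b_1(M)=3$. The image meets each summand $H^1(T_i;\mathbb Q)$ trivially, so by duality it projects onto each summand. Thus the classes vanishing on $T_i$ form a line. Let $z_i$ be an integral generator of this line.

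### Step 2. Vertex classes

For each vertex class, choose a representative $S$ as in Lemma 3.1. By Lemma 3.2, its connected non-product part $N$ carries a two-dimensional subspace of $H_1(M;\mathbb Q)$.

We claim that $S$ meets every cusp coherently. Otherwise its guts $G$ form a dumbbell block with $\alpha_+$ and $\alpha_-$ parallel in $\partial M$. Only $\gamma$ can then be a characteristic annulus of $G$. So $N$ is $G$, possibly with a solid torus attached along $\gamma$. By Proposition 4.1(1), $\alpha_\pm$ span $H_1(N;\mathbb Q)$. Its image therefore has dimension at most one, a contradiction.

In particular, vertex classes are nonzero on every cusp, and $z_i$ is not a vertex class.

### Step 3. Each $z_i$ lies over an edge of the norm ball

Represent $z_i$ by a taut surface missing $T_i$. By Gabai [Ga, Corollary 2.4], it remains norm-minimizing in all but at most one Dehn filling of $T_i$. Choose a non-exceptional slope $\mu$. By Step 1, there is an integral class $u$ whose boundary on $T_i$ is a nonzero multiple of $\mu$.

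Taut representatives of $kz_i\pm u$ cap off in the filled manifold, with strictly smaller Thurston complexity. The two capped classes sum to $2kz_i$. Hence

$$2k\,x(z_i)<x(kz_i+u)+x(kz_i-u)\qquad\text{for all }k\ge1.$$

So $x$ is not linear near $z_i$. Since $b_1(M)=3$ and $z_i$ is not a vertex class, it lies over the interior of an edge.

Thus $z_i$ is a positive combination of two independent vertex classes on which $x$ is additive. Their representatives $S_i'$ and $S_i''$ from Step 2 meet $T_i$ coherently, with the same slope and opposite orientations.

### Step 4. These surfaces are totally geodesic pants

Let $S$ be $S_i'$ or $S_i''$, with guts $G$. By Lemma 3.3, an annulus of $T_i$ is a cusp of $G$. By coherence, it joins $R_+$ to $R_-$.

If $G$ were of dumbbell type, this annulus would be $\gamma$. Then $R_+^*$ would represent a nonzero class with boundary only on $T_i$, contradicting Step 1. So $G$ is of theta type.

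Any bijection between the cusps of two hyperbolic thrice-punctured spheres is realized by an isometry of either orientation. We can therefore glue $R_+$ to $R_-$ isometrically so that each annular cusp closes up on itself. This produces an orientable three-cusped manifold of volume $\operatorname{vol}(G)\le\operatorname{vol}(M)$.

By minimality, equality holds. By Theorem 2.1(3), $S$ is totally geodesic, so $M$ cut along $S$ is $G$. Hence $S$ is a pants meeting each cusp once. Call any totally geodesic pants meeting each cusp once *good*.

### Step 5. Three pants form a chain

The following elementary observations are special cases of the analysis in [Y2].

Two distinct good pants intersect, since otherwise Theorem 2.1(1) gives $\operatorname{vol}(M)\ge2v_8$. They meet in disjoint simple geodesic lines. On any one cusp all their boundary intersections have the same sign, while the two ends of a line have opposite signs. So each line joins distinct cusps.

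A pants has exactly one such line, called a *seam*, for each pair of cusps. The signs prevent all three seams from occurring in the intersection. Thus the intersection numbers of the slopes on the three cusps are a permutation of

$$(0,1,1)\ \text{ for one common seam},\qquad(2,1,1)\ \text{ for two}.$$

We draw two consequences.

**(i) There are at most four good pants.** Each cusp has three slope classes mod 2, and two distinct good pants agree mod 2 on exactly one cusp. Suppose three pants agree on one cusp. They then take all three values on each other cusp. A fourth would have two or five agreements with them, rather than three, so there is no fourth. If no three agree on a cusp, each pants has at most one partner per cusp, which again gives the bound.

**(ii) The relation "equal, or sharing exactly one seam" is transitive.** Add the three oriented angles from the slopes of one pants to those of the other, modulo $\pi$. The angles at the two ends of a common seam are opposite. So the sum is $\theta-\theta+0=0$ for one seam, and $\theta-\theta-\theta\ne0$ for two. These angle sums are additive, which gives transitivity.

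The pair $\{S_i',S_i''\}$ has equal slopes on $T_i$, and so shares one seam. By (i), two of these three pairs have a common member. By (ii), we obtain three good pants, any two of which share exactly one seam.

Two of the pairs in this triple have equal slopes on different cusps. The third pair must then have equal slopes on the remaining cusp. Label the triple $D_1,D_2,D_3$ so that, for $\{i,j,k\}=\{1,2,3\}$, the pants $D_j$ and $D_k$ have a common slope $\mu_i$ on $T_i$. They meet in the seam from $T_j$ to $T_k$, and $\partial D_i$ crosses $\mu_i$ once.

Fill each $T_i$ along $\mu_i$. Each $D_i$ extends to a disc bounded by the core of the $i$th filling. The three discs meet in three disjoint clasp arcs. A regular neighbourhood $U$ of their union is therefore a solid torus containing a closed chain of three links.

Cut $U$ across each disc, between its two clasps. This gives three standard clasp tangles, each a cylinder containing two perpendicular half-discs. They are glued end to end by rotations through $\pm\pi/2$. Rotation through $\pi$ is a symmetry of the tangle, so we may take all three gluing rotations to be equal. A single clasp closed up by either rotation is a Whitehead curve. Hence $U\cap M$ is homeomorphic to the threefold cyclic cover $V_3$ of the Whitehead link exterior $V$.

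The torus $\partial U$ is incompressible in $V_3$ and has all three cusps of $M$ on that side. Since $M$ is atoroidal and irreducible, it bounds a solid torus on the other side. So **$M$ is a Dehn filling of $V_3$ along $\partial U$.**

### Step 6. The filling slope

Let $\mathfrak m,\mathfrak l$ be the meridian and longitude of the corresponding Whitehead link component. The cover unwraps $\mathfrak m$. So the filling slope projects to $p\mathfrak m+q\mathfrak l$, where $p=3p'$ and $\gcd(p',q)=1$.

If $q=0$, then $M$ is the threefold cyclic cover of the complement of one Whitehead component, branched over the other. This is the complement of the alternating 3-chain, so $M\cong\mathbb M$.

If $|q|=1$ or $2$, then $\gcd(p,q)=1$, and $M$ is an unbranched threefold cover of a one-cusped hyperbolic manifold. By [CM], $\operatorname{vol}(M)\ge6v_3>\frac32v_8$, a contradiction.

Suppose $|q|\ge3$. By [NR, §6], each $\zeta$ in the upper half-plane gives a possibly incomplete hyperbolic structure on $V$, complete at the other cusp. It consists of four ideal tetrahedra with shapes $\zeta,\zeta,-1/\zeta,-1/\zeta$. With suitable orientations, the logarithmic holonomies of $\mathfrak m$ and $\mathfrak l$ are

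$$\mathsf u=\log\zeta+\log(\zeta+1)-\log(\zeta-1),\qquad \mathsf v=4\log\zeta-2\pi i.$$

We solve $p\mathsf u+q\mathsf v=2\pi i$ by the variational method of Casson and Rivin.

Let $a,b$ be the angles of the triangle $(0,1,\zeta)$ at $1,\zeta$. Let $c,d$ be the angles of the triangle $(0,\zeta,-1)$ at $\zeta,-1$. The angle sum and the imaginary part of the filling equation read

$$a+b+c+d=\pi,\qquad (p+2q)(d-b)+2q(c-a)=2\pi.\tag{$**$}$$

The four tetrahedra have total volume $2f$, where $f=\Lambda(a)+\Lambda(b)+\Lambda(c)+\Lambda(d)$ and $\Lambda$ is the Lobachevsky function.

Maximize $f$ over all nonnegative solutions of $(**)$. One positive solution is

$$b=d=\frac\pi4,\qquad c=\frac\pi4+\frac\pi{2q},\qquad a=\frac\pi4-\frac\pi{2q}.$$

Since $\Lambda>0$ on $(0,\pi/2)$, this solution has $f>2\Lambda(\pi/4)=v_8/4$.

No angle equals $\pi$ at the maximum, since then $f=0$. No angle equals $0$ either, since $\Lambda'(t)=-\log(2\sin t)$ tends to $+\infty$ as $t\to0$. So there are Lagrange multipliers $\lambda,\kappa$ with

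$$(\log\sin a,\ \log\sin b,\ \log\sin c,\ \log\sin d)=\lambda(1,1,1,1)+\kappa(-2q,\,-p-2q,\,2q,\,p+2q).$$

In particular, $\sin a/\sin b=\sin d/\sin c=e^{\kappa p}$. By the sine rule, the two triangles fit together at a point $\zeta$ with $|\zeta|=e^{\kappa p}$. At this point

$$\operatorname{Re}\mathsf v=4\kappa p,\qquad \operatorname{Re}\mathsf u=\log(\sin a/\sin c)=-4\kappa q.$$

Thus $p\mathsf u+q\mathsf v=2\pi i$. The lifted structure on $V_3$ completes to the hyperbolic structure on $M$, and $\operatorname{vol}(M)=6f>\frac32v_8$. This is again a contradiction.

Therefore $q=0$ and $M\cong\mathbb M$. ∎

## 6. Proof of Corollary C

A non-classical tg-hyperbolic virtual link is represented by a link in a thickened closed surface of genus $g\ge1$. If $g\ge2$, Theorem 2.1(1) gives volume at least $2v_8$. If $g=1$, the complement has at least three cusps, and Theorem A gives the bound.

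Equality requires a knot in $T^2\times I$ with complement $\mathbb M$. The three cusps of $\mathbb M$ are equivalent under symmetries, and each has exactly one filling that yields $T^2\times I$ [MP, Theorem 1.1]. So the knot is unique up to homeomorphism of $T^2\times I$. It is the virtual trefoil [A+, §5]. ∎

## References

- [Ad] C. Adams, *Thrice-punctured spheres in hyperbolic 3-manifolds*, Trans. AMS 287 (1985).
- [A+] C. Adams, O. Eisenberg, J. Greenberg, K. Kapoor, Z. Liang, K. O'Connor, N. Pacheco-Tallaj, Y. Wang, *TG-hyperbolicity of virtual links*, arXiv:1904.06385.
- [Ag] I. Agol, *The minimal volume orientable hyperbolic 2-cusped 3-manifolds*, Proc. AMS 138 (2010).
- [AST] I. Agol, P. Storm, W. Thurston, *Lower bounds on volumes of hyperbolic Haken 3-manifolds*, J. AMS 20 (2007).
- [AZ] I. Agol, Y. Zhang, *Guts in sutured decompositions and the Thurston norm*, preprint (2022).
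- [CFW] D. Calegari, M. Freedman, K. Walker, *Positivity of the universal pairing in 3 dimensions*, J. AMS 23 (2010).
- [CM] C. Cao, R. Meyerhoff, *The orientable cusped hyperbolic 3-manifolds of minimum volume*, Invent. Math. 146 (2001).
- [DL] J. Dinkelbach, B. Leeb, *Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds*, Geom. Topol. 13 (2009).
- [Ga] D. Gabai, *Foliations and the topology of 3-manifolds II*, J. Differential Geom. 26 (1987).
- [He] J. Hempel, *3-Manifolds*, Ann. of Math. Studies 86 (1976).
- [JO] W. Jaco, U. Oertel, *An algorithm to decide if a 3-manifold is a Haken manifold*, Topology 23 (1984).
- [JS] W. Jaco, P. Shalen, *Seifert fibered spaces in 3-manifolds*, Mem. AMS 220 (1979).
- [Jo] K. Johannson, *Homotopy equivalences of 3-manifolds with boundaries*, Lecture Notes in Math. 761 (1979).
- [MP] B. Martelli, C. Petronio, *Dehn filling of the "magic" 3-manifold*, Comm. Anal. Geom. 14 (2006).
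- [MS] W. Meeks, P. Scott, *Finite group actions on 3-manifolds*, Invent. Math. 86 (1986).
- [Mi] Y. Miyamoto, *Volumes of hyperbolic manifolds with geodesic boundary*, Topology 33 (1994).
- [NR] W. Neumann, A. Reid, *Arithmetic of hyperbolic manifolds*, in Topology '90, de Gruyter (1992).
- [T1] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes.
- [T2] W. Thurston, *A norm for the homology of 3-manifolds*, Mem. AMS 339 (1986).
- [Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
- [Wi] D. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Studies 209 (2021).
- [Y1] K. Yoshida, *The minimal volume orientable hyperbolic 3-manifold with 4 cusps*, Pacific J. Math. 266 (2013).
- [Y2] K. Yoshida, *Unions of 3-punctured spheres in hyperbolic 3-manifolds*, Comm. Anal. Geom. 29 (2021).
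- [Zh] Y. Zhang, *Guts and the minimal volume orientable hyperbolic 3-manifold with 3 cusps*, arXiv:2304.09950.
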